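\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\Z{{\mathbb Z}}\def\N{{\mathbb N}}\def\R{{\mathbb R}}
\def\P{{\mathbb P}}\def\E{{\mathbb E}}
\def\b{\beta}\def\k{\kappa}\def\s{\sigma}\def\e{\varepsilon}
\def\G{\Gamma}\def\L{\Lambda}

\begin{document}
\title{Re-entrant phase coexistence for the $d$--dimensional Ising model in an oscillating field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the low temperature phase diagram of the nearest neighbour kinetic Ising model on $\Z^d$, $d\geq2$, in a weak periodic field, for an open set of waveforms containing arbitrarily small perturbations of the sinusoid. For a period $\exp(\b a)$, there is one phase if $0<a<\k_1$, there are two if $\k_1<a<\k_d$, and there is one again if $a>\k_d$. Here $\k_n$ is the relaxation exponent of the $n$--dimensional model in a constant field. The three regimes survive any small perturbation of the field, including a static bias.
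\end{abstract}

\section{Introduction}

A ferromagnet prepared in the minus phase and placed in a small positive field relaxes by nucleation and growth of droplets. For the kinetic Ising model on $\Z^d$ at very low temperature, this takes a time $\exp(\b\k_d)$. The result is due to Dehghanpour and Schonmann \cite{DS2} for $d=2$ and to Cerf and Manzo \cite{CM2} for all $d$. In both cases the argument was first developed on an irreversible growth model \cite{DS1,CM1}.

We ask what happens when the field is reversed periodically, as in a hysteresis experiment. Mean field computations \cite{TO} and simulations \cite{SRN,KWRN} predict a dynamic phase transition when the period is comparable to the lifetime of the metastable phase: a faster field should let the system remember its initial state for ever. The driven system is not described by a Gibbs measure, and we know of no published proof of this transition for the nearest neighbour model.

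We consider fields which are negative for more than half of the time, but whose highest peak is positive. In every dimension $d\geq2$, we prove that the transition occurs at the period $\exp(\b\k_d)$. We also find a second transition, at the period $\exp(\b\k_1)$, below which the memory is lost again. Between the two, the Gibbs phase rule fails. A static bias is usually regarded as conjugate to the order parameter, also for asymmetric waveforms \cite{QB}. Here the two phases coexist on an interval of biases which does not shrink with the temperature.

The following heuristics explain the three regimes. An interface normal to $(1,\dots,1)$ is made of corners. It moves at a speed of order one, whatever the strength of the field, so it follows the sign which lasts longer. An interface normal to $(1,\dots,1,0)$ is made of edges and moves by one--dimensional nucleation. In a field of strength $h$ its speed is $\exp(-\b\k_1(h))$, so it follows the sign which has the higher peak. For our fields,
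$$\text{minus advances along }\pm(1,\dots,1,1)\,,\qquad
\text{plus advances along }\pm(1,\dots,1,0)\,.$$
A droplet of either sign therefore lies in a slab whose two faces move inwards, and both phases are stable. If the period exceeds $\exp(\b\k_d)$, a single peak is long enough to destroy the minus phase. If the period is below $\exp(\b\k_1)$, a peak is too short to complete a row on an edge. The minus phase then repairs all the damage and slowly invades the lattice. This last regime is delicate, because the fluctuations which make a minus droplet grow are much rarer than those which damage it.

Several ideas come from earlier work. Coexistence on an open set of parameters was discovered by Toom \cite{T}; see also \cite{BG}. That it can result from orientation dependent velocities was observed numerically in \cite{LGE}. The squeezing of droplets underlies an example of Toom and the automata of Lake and Ro \cite{LR}, and driven Hamiltonians have been designed to imitate such rules \cite{LR,SLK}. Section~\ref{toom} is a variant of Toom's argument, close to the cycles of \cite{SST}. The speed of an edge goes back to \cite{KS,DS1}, and our shells adapt the sandwich construction of \cite{CM1}. The induction on the dimension of a face follows Schonmann \cite{S}. We do not treat the pure sinusoid, for which all the velocities vanish by symmetry.

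\section{Main result}

A configuration $\s\in\{-1,+1\}^{\Z^d}$ is identified with its set of plus sites. Let $S(x,\s)$ be the sum of the spins of the neighbours of $x$. In a field $\lambda(x,t)\in(-1,1)$, the spin at $x$ flips at the Metropolis rate
$$\exp\Big(-\b\big[\s(x)\big(S(x,\s)+\lambda(x,t)\big)\big]^+\Big)\,.$$
We denote by $\s^-_t$ and $\s^+_t$ the processes started from all minus and all plus. In the coupling of section~\ref{graph}, every other process lies between them. We say that there is \emph{one phase} if
$$\Delta(t)=\sup_x\P\big(\s^-_t(x)\neq\s^+_t(x)\big)\longrightarrow0\qquad\text{as }t\to\infty\,.$$

Let $p_n(m)$ be the least perimeter of a set of $m$ sites in $\Z^n$. The energy of the $n$--dimensional critical droplet \cite{N} and the relaxation exponent are
$$\G_n(h)=\max_m\big(p_n(m)-hm\big)\,,\qquad \k_n(h)=\frac{\G_1(h)+\dots+\G_n(h)}{n+1}\,.$$
They are continuous and decreasing in $h$, and $\k_1(h)=1-h/2$. For $n\geq2$, the bounds $2nm^{1-1/n}\leq p_n(m)\leq2n\lceil m^{1/n}\rceil^{n-1}$ give
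\begin{equation}\label{asy}
(n+1)\k_n(h)\,\sim\,\G_n(h)\,\sim\,2\big(2(n-1)/h\big)^{n-1}\qquad\text{as }h\to0\,.
\end{equation}

\noindent{\bf Hypothesis on the waveform.}
The function $f$ is right continuous with period $1$, and $\sup f=1>\sup(-f)$. Moreover $f$ is bounded above by a negative constant on an interval of length larger than $1/2$.
\medskip

Up to normalisation and sign, this covers every rectangular wave of mean zero except the symmetric one. It also covers $\cos2\pi t+c\cos4\pi t$ for every $c\in(0,1]$. The mean of $f$ may have either sign.

\begin{theorem}[Phase diagram]\label{main}
Let $d\geq2$ and let $f$ satisfy the hypothesis. Let $h>0$ be sufficiently small and let $\alpha>0$. There exist $\delta,\gamma,\b_0>0$ such that the following holds for $\b\geq\b_0$ and for every field satisfying
$$\forall x,t\qquad|\lambda(x,t)-hf(t/P)|\leq\delta\,.$$
$\bullet$ If $e^{\b\alpha}\leq P\leq e^{\b(\k_1(h)-\alpha)}$, there is one phase.

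\noindent$\bullet$ If $e^{\b(\k_1(h)+\alpha)}\leq P\leq e^{\b(\k_d(h)-\alpha)}$, there are two phases:
$$\forall x,t\qquad\P\big(\s^-_t(x)=+1\big)\leq e^{-\gamma\b}\,,\qquad\P\big(\s^+_t(x)=-1\big)\leq e^{-\gamma\b}\,.$$
$\bullet$ If $P\geq e^{\b(\k_d(h)+\alpha)}$, there is one phase.
\end{theorem}

The perturbation of the field is arbitrary. It may be a constant, or a bounded quenched random field. In equilibrium, the former destroys coexistence in every dimension, and the latter does so in dimension two \cite{AW}.
\medskip

\noindent{\bf Terminology.}
A quantity $p$ is ES if $\limsup\b^{-1}\ln p<0$ as $\b\to\infty$, and SES if this limit is $-\infty$. We write $|x|$ for the supremum norm and $B(x,r)$ for its balls. Two space--time points carrying a plus are linked if they are neighbours at the same time, or if they are at the same site and the spin stays plus in between. This defines the space--time clusters. The diameter of a cluster is that of its spatial projection, and a cluster is \emph{large} if its diameter is at least $\ln\ln\b$. We set $L_d=(\G_d-\k_d)/d$.

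We use the following results of Cerf and Manzo. The third is part of theorem 1.2 of \cite{CM2}. The first two are stated in section 1.4 of \cite{CM2} and proved in its sections 4 to 6.

\begin{theorem}[\cite{CM2}]\label{cm}
There exists $h_0>0$ such that the following holds for irrational $h<h_0$. Consider the process in a cube with minus boundary conditions and constant field $h$, started from all minus.

\noindent{\rm(i)} If the side is $\ln\b$, a large cluster appears before time $e^{\b\k}$ with probability at most $e^{\b(\k-\G_d)+o(\b)}$.

\noindent{\rm(ii)} If the side is $e^{\b L}$ and $\k<\k_d$, the probability that a cluster of diameter larger than $e^{\b L_d}$ appears before time $e^{\b\k}$ is SES.

\noindent{\rm(iii)} If the side is $e^{\b L}$ and $\k>\max(\G_d-dL,\k_d)$, the centre is plus at time $e^{\b\k}$ with probability tending to $1$.
\end{theorem}

We split theorem~\ref{main} into three propositions. In them, $h$ is small and irrational, $0<h'<1$, $0<\theta<1$, and the field depends on $\b$, with $\b^{-1}\ln P\to a>0$. A field is of \emph{type} $(h,h',\theta)$ if $\lambda\leq h$ always, and $\lambda\leq-h'$ during an interval of length $(1-\theta)P$ and its translates by multiples of $P$. The minus phase is \emph{stable} if $\sup_{x,t}\P(\s^-_t(x)=+1)$ is ES.

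\begin{proposition}[The longer sign]\label{dur}
Let the field be of type $(h,h',\theta)$ with $\theta<1/2$.

\noindent{\rm(i)} If $a<\k_d(h)$, the minus phase is stable.

\noindent{\rm(ii)} If $a<\k_1(h)$, there is one phase for $\b$ large.
\end{proposition}

\begin{proposition}[The stronger sign]\label{str}
Let the field be of type $(h,h',\theta)$ with $h'>h$. If $\k_1(h')<a<\G_d(h)/(d+1)-4\cdot3^d$, the minus phase is stable.
\end{proposition}

\begin{proposition}[Long periods]\label{long}
Suppose that $\lambda\geq h$ during an interval of length $\theta P$ in each period. If $\k_d(h)<a\leq\infty$, there is one phase for $\b$ large.
\end{proposition}

Let us deduce theorem~\ref{main}. By compactness, it is enough to consider sequences along which $\b^{-1}\ln P$ has a limit in $(0,\infty]$. Take $\delta$ small. Propositions~\ref{dur} and~\ref{long}, applied with irrational values close to $h$, give the first case, the third case, and the stability of the minus phase in the second case. Now exchange the signs. Fix $\mu$ with $\sup(-f)<\mu<1$. The field $-\lambda$ is of type $(h_1,h-2\delta,\theta)$ for some $\theta<1$ and some irrational $h_1\leq\mu h$. By \eqref{asy}, we have $\k_d(h)<\G_d(\mu h)/(d+1)-4\cdot3^d$ for $h$ small. Proposition~\ref{str} then gives the stability of the plus phase.

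\section{Graphical construction}\label{graph}

Each site carries two Poisson processes of rate one on $\R$, the $+$ marks and the $-$ marks. Each mark has a uniform label $U\in[0,1]$, and all these objects are independent. A $+$ mark sets the spin to $+1$ if $U\leq\exp(-\b[S+\lambda]^-)$. A $-$ mark sets it to $-1$ if $U\leq\exp(-\b[S+\lambda]^+)$. This coupling is monotone in the initial configuration, the boundary conditions and the field.

The field is \emph{favourable} when $\lambda\leq-h'$. A $+$ mark is \emph{rare} if $U\leq e^{-\b h'}$, and it is a \emph{seed} if $U\leq e^{-\b(2-h)}$. Seeds are rare. A $-$ mark is \emph{forcing} if $U\leq e^{-\b(2d+1)}$. We shall constantly use three facts.
\begin{itemize}
\item In a favourable field, a $+$ mark which is not rare acts only at a site with at least $d+1$ plus neighbours. A $-$ mark always acts at a site with at most $d$ plus neighbours.
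\item If $\lambda\leq h$, a $+$ mark which is not a seed acts only at a site with at least $d$ plus neighbours.
\item A forcing mark always acts.
\end{itemize}
An \emph{influence path} is a sequence of non--forcing marks with increasing times, whose consecutive sites are neighbours. Disagreements between coupled processes travel along influence paths. For a given site and a given time interval of length $t$,
\begin{equation}\label{inf}
\P(\text{an influence path with $n$ marks ends at the site})\leq(4det/n)^n\,.
\end{equation}

\noindent{\bf Corner growth.}
We order $\Z^d$ coordinatewise and we set
$$\psi(x)=x_1+\dots+x_d\,,\qquad\chi(x)=x_1+\dots+x_{d-1}\,.$$
For $v\in\N^d$, let $T(v)$ be the last passage time from $0$ to $v$ with i.i.d.\ exponential weights of mean one. By \cite{M}, $\E T(v)=G(v)+o(|v|)$, where $G$ is continuous on $\R_+^d$, homogeneous and superadditive, and $\psi\leq G\leq C\psi$. The time $T(v)$ is a Lipschitz function of the weights with constant $\sqrt{\psi(v)+1}$. The Poincar\'e inequality for the exponential law \cite[section 3.1]{Le} therefore gives
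\begin{equation}\label{conc}
\P\big(|T(v)-\E T(v)|\geq t\big)\leq C\exp\big(-ct/\sqrt{\psi(v)+1}\big)\,.
\end{equation}
Given a family of marks, the corner growth from a down--set occupies $x$ at the first mark at $x$ after $x-e_1,\dots,x-e_d$ are all occupied. The corner growth from an up--set is defined symmetrically. By lack of memory, the occupation times have the law of last passage times.
\medskip

\noindent{\bf Regular cells.}
We use the scales
$$K=\lceil\ln\b\rceil\,,\quad N=K^{5d}\,,\quad u=\b^3\,,\quad w=\b u\,,\quad V=40d\,,\quad b=20VP\,.$$
Integer parts are omitted. When a duration is cut into steps, the remainder is absorbed in one longer step. We partition $\Z^d$ into cubes of side $b$, called blocks. A \emph{cell} is a block together with a period $((k-1)P,kP]$. Consider a cell with $k=1$, and let $\L$ be the union of its block and the adjacent blocks. Fix $\e\in(0,1/4)$. The cell is \emph{regular} if the non--forcing marks in $\L\times(-2u,P]$ satisfy the following conditions.
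\begin{enumerate}
\item[(R1)] If $t-s\geq u$, every influence path in $(s,t]$ has fewer than $V(t-s)$ marks.
\item[(R2)] Every site has a $-$ mark in every time interval of length $\b^2$.
\item[(R3)] Every space--time box of side $\b^7$ contains at most $K$ rare marks.
\item[(R4)] Let $B(y,2u)\subset\L$ and let $t$ be one of the exponentially many deterministic times used below. The corner growth with $-$ marks started at time $t$ from $\{z\leq y:G(y-z)\geq(1-\e)u\}$ reaches $y$ by time $t+u$. If $(1+\e)u\leq G(v)\leq2u$, the corner growth with $+$ marks started at time $t$ from the complement of $\{z\leq y+v\}$ does not. The same holds after any reflection of the axes.
\end{enumerate}
By \eqref{inf}, \eqref{conc} and union bounds, a cell is regular up to a SES event. Condition (R1) implies that $\s_t(x)$ is unchanged if we freeze arbitrary spins outside $B(x,V(t-s))$ during $(s,t]$.

In each proof, a cell will be called \emph{defective} if it is not regular or if some further conditions fail. These conditions will involve only the marks in $\L\times(-2u,P]$. The cells split into $2\cdot3^d$ classes, within which these regions are disjoint. Thus, if each cell is defective with probability at most $p$,
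\begin{equation}\label{q}
\P(\text{$m$ given cells are defective})\leq q^m\,,\qquad q=p^{1/(2\cdot3^d)}\,.
\end{equation}

\section{Toom's argument}\label{toom}

The point $(x,k)\in\Z^d\times\Z$ belongs to the cell formed by the block of $x$ and the $k$--th period. We use the distance
$$\rho\big((x,k),(y,l)\big)=\max\big(|x-y|/b,\,|k-l|\big)\,.$$
Let $A\geq1$. An \emph{$A$--chain of size $m$} from $z_0$ is a sequence $z_1,\dots,z_m$ of points lying in distinct defective cells, with $\sum_i\rho(z_{i-1},z_i)\leq Am$. Index the cells by $\Z^{d+1}$. The number of sequences of cells that such a chain can visit is at most $e^{2m}(\sum_ce^{-|c|/A})^m$. By \eqref{q},
\begin{equation}\label{count}
\P(\text{an $A$--chain of size $m$ starts in a given cell})\leq(CA^{d+1}q)^m\,.
\end{equation}

\begin{lemma}\label{loop}
Let $\phi$ be $A$--Lipschitz for $\rho$. Let $z=z_0,z_1,\dots,z_n,z_{n+1}=z$ satisfy
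\begin{equation}\label{step}
\rho(z_i,z_{i+1})\leq\phi(z_{i+1})-\phi(z_i)+4A^2\,.
\end{equation}
Suppose that an $A$--chain starts from each of $z_1,\dots,z_n$. Then an $A'$--chain, made of cells of these chains, starts from $z$. Here $A'=CA^2$, and the size of the chain is at least $\max_i\rho(z,z_i)/A'$.
\end{lemma}

\begin{proof}
Let $m_i$ be the size of the chain from $z_i$. Its cells lie in the ball of centre $z_i$ and radius $r_i=2Am_i$. Examine these balls by decreasing radius, and select each one which is disjoint from those already selected. Every $z_i$ can then be labelled by a selected index $j$ with $\rho(z_i,z_j)\leq2r_j$. Two points with the same label $j$ satisfy \eqref{step} with $16A^2m_j$ in place of $4A^2$.

Cut the sequence into two arcs at a point farthest from $z$. On each arc, jump from the current point to the last point of the arc with the same label, move to the next point, and repeat. We obtain a closed sequence through the farthest point, in which each label is used at most twice. Let $m$ be the sum of the $m_j$ over the labels used. When we add up the inequalities, the terms in $\phi$ cancel, so the new sequence has length at most $CA^2m$. For each label $j$ used, insert a round trip through the chain from $z_j$. This costs at most $10Am_j$. The $m$ cells visited in this way are distinct, because the selected balls are disjoint.
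\end{proof}

\begin{corollary}\label{tree}
Let $\phi$ be $A$--Lipschitz. Consider a finite binary tree of space--time points in which each internal node $z$ has children $z^+,z^-$ with
$$\rho(z,z^\pm)\leq A\,,\qquad\pm\big(\phi(z^\pm)-\phi(z)\big)\geq\rho(z,z^\pm)\,.$$
If an $A$--chain starts from each leaf, then the conclusion of lemma~\ref{loop} holds for the root and the leaves.
\end{corollary}

\begin{proof}
Order the leaves so that the subtree of $z^+$ always precedes that of $z^-$. The first leaf is reached from the root by $+$ steps and the last one by $-$ steps, so the two extreme pairs satisfy \eqref{step}. Let $e,e'$ be consecutive leaves with last common ancestor $v$. Then $e$ is reached from $v^+$ by $-$ steps and $e'$ is reached from $v^-$ by $+$ steps. Hence
$$\rho(e,e')\leq\phi(v^+)-\phi(e)+2A+\phi(e')-\phi(v^-)\leq\phi(e')-\phi(e)+4A^2\,.\qedhere$$
\end{proof}

\section{Evolution in a favourable field}\label{fav}

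In this section and the next, we work in a regular cell, within distance $10VP$ of its block. The process $\s$ has an arbitrary initial configuration. All the statements remain true after reflections of the axes.

Let $Z_t$ be the set of sites within distance $K^2$ of a rare mark occurring in $(t-2u,t]$. We discard these thermal fluctuations and follow the set
$$X_t=\s_t\setminus Z_t\,.$$
A set is \emph{sparse} if it has at most $K^{4d}$ points in each ball of radius $\b^5$. By (R3), $Z_t$ is sparse.

A set $D$ is \emph{solid} if every $M\subset D$ with $1\leq|M|\leq N$ contains a site having at least $d$ neighbours in $D\setminus M$. We need three examples.
\begin{itemize}
\item A down--set. Take a site of $M$ minimising $\psi$.
\item A box with sides larger than $N$. Choose a point of the box sharing no coordinate with a site of $M$, and take a site of $M$ nearest to it in $\ell^1$.
\item The union of $\{\chi<m\}$ and of a segment of more than $N$ sites in $\{\chi=m\}$, parallel to $e_d$. If $M$ meets $\{\chi<m\}$, minimise $\psi$ there. Otherwise take a site of $M$ adjacent to a site of the segment outside $M$.
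\end{itemize}

\begin{lemma}[Healing]\label{heal}
Suppose that the field is favourable during $(s,t]$, where $u\leq t-s\leq2u$. Let $D$ be solid, let $x\in D$ and let $B=B(x,V(t-s))$. If $|\s_s\cap D\cap B|\leq2K^{4d}$, then $x\notin X_t$. Moreover $\s_t(x)\leq\widetilde\s_t(x)$ for every process $\widetilde\s$ which evolves in $D\cap B$ with a field at least $\lambda$ and is plus outside $D$.
\end{lemma}

\begin{proof}
By (R1) and monotonicity, we may freeze the spins to plus outside $D$ and to minus in $D\setminus B$. The plus sites in $D$ are then contained in the set $M$ which starts from $\s_s\cap D\cap B$ and evolves in $D\cap B$ as follows. A rare mark adds its site. Another $+$ mark adds it if $S\geq2$, and a $-$ mark removes it if $S\leq0$. Here $S$ is computed in the configuration $M\cup D^c$.

Let $\mathcal E(M)$ be $|M|$ plus the variation of perimeter from $D^c$ to $D^c\cup M$. Adding a site changes $\mathcal E$ by $1-S$, and removing it changes $\mathcal E$ by $S-1$. So a flip at a rare mark raises $\mathcal E$ by at most $2d+1$, and every other flip lowers it by at least $1$. If $|M|\leq N$, solidity allows us to remove the sites of $M$ one by one with $S\leq0$, whence
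$$|M|\leq\mathcal E(M)\leq(2d+1)|M|\,.$$
There are at most $K$ rare marks. Therefore $|M|$ stays below $N$ and the total number of flips is at most $N$. While $M$ is not empty, one of its sites has $S\leq0$, and by (R2) a flip occurs within a time $\b^2$. Thus $M$ is empty at some time $s'<s+u$. From then on the process is below $\widetilde\s$.

After time $s'$ there are at most $(2d+2)K$ flips. A site of $D$ has at most $d$ neighbours outside $D$, so each site added to $M$ carries a rare mark or is adjacent to $M$. Hence $M\subset Z_t$ at time $t$.
\end{proof}

Since $Z$ is sparse, we can iterate the lemma. If $D$ is solid and the field is favourable during $(s,t]$, where $t-s\geq u$, then
\begin{equation}\label{pers}
x\in X_t\cap D\quad\Longrightarrow\quad X_s\cap D\cap B(x,V(t-s))\neq\emptyset\,.
\end{equation}

\begin{lemma}[Corners]\label{fcor}
Suppose that the field is favourable during $(s,t]$, where $t-s\geq w$. If $x\in X_t$, there exists $y\in X_s\cap B(x,V(t-s))$ with $y\leq x$ and $G(x-y)\geq(1-2\e)(t-s)$.
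\end{lemma}

\begin{proof}
We go backwards in time by steps of duration $u$. Given $y\in X_{t'+u}$, we apply \eqref{pers} to $D=\{z\leq y\}$ and find $y'\in X_{t'}\cap B(y,Vu)$ with $y'\leq y$.

Call the step good if $B(y,2Vu)\times(t'-2u,t'+u]$ contains no rare mark. In that case $X_{t'}$ and $\s_{t'}$ agree on $B(y,Vu)$. Moreover, a down--set of minus spins stays minus, and it expands at least as fast as the corner growth. By (R4), we can then choose $y'$ with $G(y-y')\geq(1-\e)u$. By (R3), at most $4K$ out of any $\b$ consecutive steps are not good. We conclude by the superadditivity of $G$.
\end{proof}

\begin{lemma}[Edges]\label{fedge}
Let $\k>\k_1(h')$ and $e^{\b\k}\leq\tau\leq P$. Suppose that the field is favourable during a given interval $(s,s+\tau]$. Up to a SES event, for every $x\in X_{s+\tau}$ there exists $y\in X_s\cap B(x,2V\tau)$ with $\chi(y)<\chi(x)$.
\end{lemma}

\begin{proof}
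Let $H=\{\chi<\chi(x)\}$ and suppose that $X_s$ misses $H\cap B(x,2V\tau)$. By \eqref{pers}, $X_t$ misses $H\cap B(x,V\tau)$ for $s+u\leq t\leq s+\tau$.

Let $y\in x+\Z e_d$ with $|y-x|\leq\tau/\b^4$, and let $s+u\leq t\leq s+\tau/2$. We say that $(y,t)$ is a success if:
\begin{itemize}
\item $B(y,2N)$ has no rare mark in $(t-2u,t]$ and no $+$ mark in $(t,t+1]$;
\item the sites $y,y+e_d,\dots,y+Ne_d$ receive $-$ marks in this order during $(t,t+1]$, the first one with a label at most $e^{-\b(2-h')}$.
\end{itemize}
This has probability at least $e^{-\b(2-h')-o(\b)}$. We can find $\tau^2e^{-o(\b)}$ independent trials, and $2\k>2-h'$. So, up to a SES event, there is a success for every $x$.

In a success, the neighbours in $H$ of the segment are minus during $[t,t+1]$. The first mark acts because $S\leq2$, and the others act because $S\leq0$. The segment is therefore minus at time $t+1$.

Suppose now that $X_{t'}$ misses a segment $I\subset B(x,\tau/2)$ of the line, with more than $N$ sites. Let $I'$ be $I$ with one more site at each end. Lemma~\ref{heal}, applied to $H\cup I'$, shows that $X_{t'+u}$ misses $I'$. Thus the segment reaches $x$ within a time $\tau/\b$, and \eqref{pers} yields $x\notin X_{s+\tau}$.
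\end{proof}

\section{Control of the speed of growth}

Let the field be of type $(h,h',\theta)$. We choose the origin of time so that it is favourable during $[0,u]$ and $[s,P]$, where $s=u+\theta P$. During $[u,s]$, pluses appear spontaneously, and we separate them from those which come from $X_0$. We do this in two settings: in the bulk for $a<\k_d(h)$, and in a box for $a<\k_1(h)$.

\subsection{The bulk}

Let $\eta$ be the process in $\L$ with minus boundary conditions and constant field $h$, started from all minus at time $0$. The \emph{droplets} are the spatial projections of its large clusters.

\begin{lemma}\label{bulk}
Let $a<\k_d(h)$.

\noindent{\rm(i)} If $(d+1)a<\G_d$, there is no droplet before time $P$, except on an event of probability at most $e^{\b((d+1)a-\G_d)+o(\b)}$. Otherwise $r=e^{\b L_d}$ is exponentially smaller than $P$. Up to a SES event, the droplets are then covered, in each ball of radius $\b^2r$, by $K$ balls of radius $6r$.

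\noindent{\rm(ii)} Let $F$ be a set of sites and $J\subset[0,P]$ an interval, with $|F|(1+|J|)\leq e^{2\b}$. Up to a SES event, the sites of $F$ outside the droplets which are plus at some time of $J$ are covered by $K$ balls of radius $2K$.

\noindent{\rm(iii)} $\P(\eta_t(x)=+1)$ is ES, uniformly over $t\leq2P$.
\end{lemma}

\begin{proof}
A cluster of $\eta$ contained in a box $Q\subset\L$ is also a cluster of the process $\eta^Q\leq\eta$ in $Q$ with minus boundary conditions. This follows by induction on the marks, because the plus neighbours of a point of the cluster belong to the cluster.

When a large cluster first appears, its diameter is at most $2\ln\ln\b+2$. By theorem~\ref{cm}(i), the process in a box $Q$ thus has a large cluster before time $2P$ with probability at most $|Q|Pe^{-\b\G_d+o(\b)}$. Taking $Q=\L$ gives the first part of (i).

Otherwise $a\geq\G_d/(d+1)>L_d$. By theorem~\ref{cm}(ii), we may assume that all the clusters have diameter at most $r$. Flag $z\in r\Z^d$ if the process in $B(z,2r)$ has a large cluster. This has probability at most $e^{\b(a-\k_d)+o(\b)}$, which is ES, and flags at distance larger than $4r$ are independent. The probability of finding $K$ such separated flags in a ball of radius $\b^2r$ is SES. A maximal separated family gives the covering in (i).

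Let $Q=B(z,K)$. For $M\subset Q$, let $H(M)$ be its perimeter minus $h|M|$. By reversibility, $\P(\eta^Q_t=M)\leq e^{-\b H(M)}$, and the mean number of jumps to $M$ per unit time is at most $|Q|e^{-\b H(M)}$. So $M$ is visited during $J$ with probability at most $(1+|J||Q|)e^{-\b H(M)}$. Let $m=\lfloor(2(d-1)/h)^d\rfloor$. The function $2dn^{1-1/d}-hn$ is concave in $n$. By \eqref{asy}, for $h$ small, we obtain $H(M)\geq\k_d+3$ if $|M|=m$, and $H(M)\geq3$ if $1\leq|M|\leq m$. There are $e^{o(\b)}$ such sets. Distinguishing whether the volume reaches $m$ before time $2P$ or not, we get
$$\P(\eta^Q\text{ is not empty at some time of }J)\leq(1+|J|)e^{-3\b+o(\b)}\,.$$
This event occurs whenever $z$ lies in a cluster which is not large at a time of $J$. These events are independent for sites at distance larger than $2K$, and (ii) follows as above. The bounds just obtained also give (iii).
\end{proof}

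In the \emph{bulk setting}, a cell is also declared defective if the conclusion of (i) fails, or if that of (ii) fails for a ball of radius $\b^5$ and an interval of length $2w$ starting at an integer time. We set
$$R=\Z^d\,,\qquad Y_t=\s_t\setminus\eta_t\,,\qquad
T=\begin{cases}0&\text{if }(d+1)a<\G_d\,,\\ \b r&\text{otherwise.}\end{cases}$$

\subsection{A box}

Let $a<\k_1(h)$ and let $R$ be a box with sides at least $10b$. Its corners are the sites lying on $d$ facets. Its edges consist of the sites lying on at least $d-1$ facets. A cell is \emph{$R$--defective} if it is not regular, or if one of the following occurs in $\L$ during the period:
\begin{itemize}
\item a ball of radius $\b^7$ contains more than $K$ seeds;
\item there is a seed within distance $\b^4$ of an edge of $R$.
\end{itemize}
The first event is SES. The second has probability at most $P^2e^{-\b(2-h)+o(\b)}$, which is ES precisely because $a<\k_1(h)$.

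Suppose that the cell is not $R$--defective. Let $\Sigma$ be the set of sites of $R$, at distance larger than $\b$ from the edges, which belong to $Z_u$ or carry a seed. Let $\mathcal C$ be the closure of $\Sigma$ under two--neighbour bootstrap percolation.

In a ball of radius $\b^6$, each coordinate takes at most $2K(2K^2+1)$ values on $\Sigma$. An internally spanned box has no two consecutive void slices. If $\mathcal C$ had a component of diameter larger than $3K^4$, the lemma of Aizenman and Lebowitz \cite{AL} would provide an internally spanned box of diameter between $K^4$ and $2K^4+1$, which is impossible. Hence $\mathcal C$ is not adjacent to the edges. Moreover each coordinate of a point of $\mathcal C$ is within $1$ of the same coordinate of a point of $\Sigma$ in its component, so $\mathcal C$ is sparse.

In the \emph{box setting} there are no droplets, and we set
$$Y_t=(\s_t\cap R)\setminus\mathcal C\,,\qquad T=0\,.$$

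\subsection{The corners}

\begin{lemma}\label{Y}
In either setting, suppose that the cell is not defective, and let $y$ be at distance larger than $\b^4$ from the corners of $R$.

\noindent{\rm(i)} If $y\in Y_{t+u}$, where $u\leq t\leq s-u$, then $Y_t$ meets $B(y,Vu)$.

\noindent{\rm(ii)} Over a subinterval of $[u,s]$ of length $w$, the sets $(\s_t\cap R)\setminus Y_t$ lie in the union of the droplets and of one sparse set.

\noindent{\rm(iii)} If $y\in Y_u$, then $X_0\cap R$ meets $B(y,Vu)$.

\noindent{\rm(iv)} If $y\in X_{s+u+T}\cap R$, then $Y_s$ meets $B(y,V(T+u))$.
\end{lemma}

\begin{proof}
Part (ii) holds by construction. For (i), it suffices by (R1) to check that a site enters $Y$ only if it has a neighbour in $Y$. In the bulk this is monotonicity. In the box, a site of $R\setminus\mathcal C$ carries no seed, so it needs $d$ plus neighbours. Off the edges, it has at most $d-2$ neighbours outside $R$ and at most one in $\mathcal C$. On an edge, it has $d-1$ neighbours outside $R$ and none in $\mathcal C$.

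In the bulk, (iii) follows from lemma~\ref{heal} with $\widetilde\s=\eta$. In the box, it follows from \eqref{pers} if $y\notin Z_u$. If $y\in Z_u$, then $y$ is within distance $\b$ of an edge, and $B(y,Vu)$ contains neither a seed nor a corner. The process started from minus on $R$, evolving in $R\cap B(y,Vu)$ and plus outside $R$, stays minus on $R$. We apply lemma~\ref{heal} with this process as $\widetilde\s$.

If $T=0$, lemma~\ref{heal} shows that $\s_s$ has more than $2K^{4d}$ sites in $R\cap B(y,Vu)$, and (iv) follows from (ii). If $T=\b r$, the same argument works once we have found a point of $X_{s+u}\cap B(y,VT)$ at distance larger than $Vu$ from the droplets.

By lemma~\ref{fcor}, a backward step of duration $w$ can change $\psi$ in the direction we wish, by an amount between $cw$ and $dVw$. Always stepping towards a given value $m$ with $|m-\psi(y)|\leq cT$, we end at a point $y'\in X_{s+u}$ with $|\psi(y')-m|\leq dVw$. The values of $m$ for which $y'$ could be within distance $Vu$ of a droplet have measure at most $K(14dr+2dVw)<2cT$. We choose $m$ outside this set.
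\end{proof}

We also need an elementary remark. Suppose that a real sequence has increments at most $J$, and at most $\gamma\geq0$ except when it lies in one of $k$ fixed intervals of length $J'$. Then
\begin{equation}\label{jump}
\text{its increase over $n$ steps is at most }n\gamma+k(J+J')\,.
\end{equation}
Indeed, extend the intervals by $J$ to the right. A primitive of the indicator function of their complement increases by at most $\gamma$ at each step.

\begin{proposition}\label{cor}
Let $\theta<1/2$. There exist $\e,c_1>0$, depending only on $d$ and $\theta$, such that the following holds in either setting. Suppose that the cell of $(x,1)$ is not defective, that $x\in X_P$ and that $x-[0,b]^d\subset R$. Then there exists $y\in X_0\cap R\cap B(x,b)$ with
$$\forall i\quad y_i\leq x_i+o(P)\,,\qquad\psi(x-y)\geq c_1P\,.$$
\end{proposition}

\begin{proof}
Fix $\mu$ with $\theta/(1-\theta)<\mu<1$. Choose $\e$ such that
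$$(1+2\e)\theta\leq\mu\big((1-3\e)(1-\theta)-\e\big)\,.$$
By the continuity of $G$, there is $\e_1>0$ such that, for a vector of $[0,VP]^d$, setting to zero the coordinates smaller than $\e_1P$ lowers $G$ by at most $\e P$.

Lemma~\ref{fcor} provides $z\in[0,VP]^d$ with $x-z\in X_{s+u+T}$ and $G(z)\geq(1-3\e)(1-\theta)P$. Let $z'$ be $z$ with its small coordinates set to zero, and let
$$v=\big\lfloor(1+2\e)\,u\,z'/G(z')\big\rfloor\,.$$
Then $(1+\e)u\leq G(v)\leq2u$, and $jv\leq\mu z'$ for $j\leq\theta P/u$.

Lemma~\ref{Y}(iv) gives $y^0\in Y_s$ within distance $o(P)$ of $x-z$. Using lemma~\ref{Y}(i), we build points $y^j\in Y_{s-ju}$ with $|y^{j+1}-y^j|\leq Vu$. We choose $y^{j+1}\leq y^j+v$ whenever this is possible. We claim that
\begin{equation}\label{claim}
\forall i\qquad y^j_i\leq y^0_i+jv_i+o(P)\leq x_i-(1-\mu)z_i+o(P)\,.
\end{equation}
Suppose that this holds up to the current step. Since $z$ has a coordinate of order $P$, the points are far from the corners of $R$. They are also far from the lower facets. Moreover $y^j+v\in R$, because $v_i>0$ implies $z_i\geq\e_1P$.

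Call the step from $y^j$ good if $B(y^j,Vu)$ contains no rare mark during the step, and no point of $(\s\cap R)\setminus Y$ at time $s-(j+1)u$. In the absence of seeds, an up--set of plus spins expands no faster than the corner growth. By (R4), a good step therefore allows the choice $y^{j+1}\leq y^j+v$.

Consider $\b$ consecutive steps starting at distance larger than $2Vw$ from the droplets. By (R3) and lemma~\ref{Y}(ii), those which are not good start within distance $Vu$ of at most $2K^{4d}$ fixed sites. By \eqref{jump}, the $i$--th coordinate increases by at most $\b v_i+o(w)$ during these $\b$ steps. This proves \eqref{claim} when there are no droplets.

Otherwise, we apply \eqref{jump} again, to $T/w$ consecutive groups of $\b$ steps. The exceptional groups start in $K$ balls of radius $7r$, and $Kr=o(T)$. So the increase during a time $T$ is at most $(T/u)v_i+o(T)$. Since $T=o(P)$, \eqref{claim} follows.

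At the end we reach a point of $Y_u$, and lemma~\ref{Y}(iii) yields $y$. Summing \eqref{claim} over $i$ gives $\psi(x-y)\geq(1-\mu)\psi(z)-o(P)\geq c_1P$.
\end{proof}

\subsection{The edges}

\begin{proposition}\label{edge}
Assume the hypotheses of proposition~\ref{str} and consider the bulk setting. We can add a SES event to the defects so that the following holds. If the cell of $(x,1)$ is not defective and $x\in X_P$, there exists $y\in X_0\cap B(x,b)$ with $\chi(x-y)\geq D$. Here $D\leq P$ and $db/D\leq e^\b$.
\end{proposition}

\begin{proof}
There are no droplets and $T=0$. Choose
$$\k_1(h')<\k<\k'<\min\big(a,\k_1(h)\big)\,.$$
Cut $[u,s]$ into intervals $[t,t+\tau]$ with $e^{\b\k'}\leq\tau\leq2e^{\b\k'}$. Let $y\in Y_{t+\tau}$ and consider the tube
$$F=\big\{z:\ |z_i-y_i|\leq\b\text{ for }i<d\,,\ |z_d-y_d|\leq V\tau\big\}\,.$$
We claim that $Y_t$ meets $F$, up to a SES event.

The mean number of seeds in $F\times[t,t+\tau]$ is ES, because $2\k'<2-h$. So we may assume that there are at most $K$ of them. By lemma~\ref{bulk}(ii), we may assume that $\eta_t\cap F$ is covered by $K$ balls of radius $2K$. There is then $k\in[1,\b-1]$ such that the shell
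$$\big\{z\in F:\ k\leq\max_{i<d}|z_i-y_i|\leq k+1\big\}$$
contains no seed and no site of $\eta_t$.

Suppose that $Y_t$ misses $F$, and freeze $\s$ to minus outside $B(y,V\tau)$. The shell is minus at time $t$. Each of its sites has $d-1$ transverse neighbours in the shell, and two neighbours along $e_d$ which are in the shell or frozen. So the shell stays minus. The inequality $\s\leq\eta$ then persists inside it, which contradicts $y\in Y_{t+\tau}$.

We now go backwards from $x$. During $[s+u,P]$, lemma~\ref{fedge} lowers $\chi$ by at least $(1-\theta)Pe^{-\b\k}/3$. We pass to $Y_s$ by lemma~\ref{Y}(iv). During $[u,s]$, the claim shows that $\chi$ increases by at most $d\b Pe^{-\b\k'}$. We return to $X_0$ by lemma~\ref{Y}(iii). We may thus take $D=Pe^{-\b\k}/\b$, and $db/D\leq e^\b$ because $\k<1$.
\end{proof}

\section{Proof of propositions \ref{dur}(i) and \ref{str}}

By monotonicity, we may replace the field by the largest one of its type, and start from all minus at the origin of time chosen above. From now on we write $X_k$ for $X_{kP}$, so that $X_0=\emptyset$.

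For proposition~\ref{dur}(i), let $\phi(x,k)=\psi(x)/D$ with $D=c_1P$. For proposition~\ref{str}, let $\phi(x,k)=\chi(x)/D$ with $D$ as in proposition~\ref{edge}. In both cases $\phi$ is $A$--Lipschitz with $A=db/D$.

Let $x\in X_k$. If the cell of $(x,k)$ is not defective, we apply proposition~\ref{cor} or~\ref{edge}, and also its image under $x\mapsto-x$. This gives two points of $X_{k-1}$ at distance at most $1$ from $(x,k)$, at which $\phi$ is respectively larger and smaller by at least $1$. Iterating, we build a binary tree. It is finite because $X_0=\emptyset$, and its leaves lie in defective cells. By corollary~\ref{tree} and \eqref{count},
$$\P(X_k\text{ meets a given block})\leq\sum_{m\geq1}\big(CA^{2(d+1)}q\big)^m\,.$$
In the first case, $A$ is constant and $q$ is ES. In the second case, $A\leq e^\b$, and lemma~\ref{bulk}(i) gives
$$\limsup_{\b\to\infty}\frac1\b\ln q\leq\frac{(d+1)a-\G_d}{2\cdot3^d}<-2(d+1)\,.$$
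The bound is ES in both cases, uniformly in $k$.

Finally, let $kP+u\leq t\leq(k+1)P+u$, and let $\eta$ be started at time $kP$. Suppose that $\s^-_t(x)=+1$. Up to a SES event, (R1) and lemma~\ref{heal} show that either $\eta_t(x)=+1$ or $X_k$ meets $B(x,b)$. Both events are ES, the first by lemma~\ref{bulk}(iii). For $t\leq u$, we simply have $\s^-_t(x)\leq\eta_t(x)$ up to a SES event.

\section{Proof of proposition \ref{long}}

For $s<t$, let $\mathcal N$ be the set of sites whose spin at time $s$ can affect $(x,t)$ through an influence path. Let $\mathcal F$ be the event that the processes restarted from all minus and all plus at time $s$ disagree at $(x,t)$. A disagreement at $(x,t)$ requires $\mathcal F$, together with a disagreement in $\mathcal N$ at time $s$. The pair $(\mathcal N,\mathcal F)$ is independent of the past, and \eqref{inf} gives $\E|\mathcal N|^2\leq C(1+t-s)^{2d}$. By the Cauchy--Schwarz inequality,
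\begin{equation}\label{sub}
\Delta(t)\leq C(1+t-s)^d\,\sup_x\P(\mathcal F)^{1/2}\,\Delta(s)\,.
\end{equation}

Choose $\k_d<\k<\k'<a$ and let $\tau=e^{\b\k'}$. We claim that $\P(\mathcal F)$ is SES if $t=s+\tau$ and $\lambda\geq h$ during $[s,t]$.

Apply theorem~\ref{cm}(iii) with $L=\k$. In the constant field $h$, starting from all minus, each site is plus at time $e^{\b\k}$ with probability at least $1/2$. By Harris' inequality \cite[theorem II.2.14]{Li}, a cube of side $N+1$ is entirely plus with probability at least $2^{-(N+1)^d}=e^{-o(\b)}$. Restarting from all minus at the multiples of $e^{\b\k}$ gives exponentially many independent trials. Partition $\Z^d$ into such cubes. Up to a SES event, each cube meeting $B(x,Vu)$ is entirely plus at some time of $[s,s+\tau/2]$.

We now use section~\ref{fav} with the signs exchanged, $h'=h$ and $\tau$ in place of $P$. The cubes are solid. By \eqref{pers}, the minus sites in $B(x,Vu)$ form a sparse set at time $t-u$. By lemma~\ref{heal}, the two processes agree at $(x,t)$. This proves the claim.

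Each period contains $n=\lfloor\theta P/\tau\rfloor\geq1$ disjoint intervals of this kind. By \eqref{sub}, a period multiplies $\Delta$ by at most $Cp^n\big((n+1)\tau/\theta\big)^{2d}$, where $p$ is SES. For $\b$ large this is less than $1/2$, uniformly in $n$. Hence $\Delta(t)\to0$.

\section{Proof of proposition \ref{dur}(ii)}

We work in the box setting with $\s=\s^+$. Times are counted in periods and distances are measured with $\rho$, except for the sides of the boxes.

The constants $A_0,\dots,A_3$ below depend only on $d$ and $\theta$. We take $\b$ so large that the following holds. For any family of at most $d+2$ boxes, call a cell defective if it is $R$--defective for one of them. Then the bound \eqref{count} is at most $e^{-m}$ for each of these constants. From now on $\b$ is fixed. We shall show that arbitrarily large boxes become minus, up to small holes. Recall that defects depend only on the non--forcing marks.

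\subsection{Holding a box}

Let $n_1=\lceil10db/(c_1P)\rceil$, which is a constant. Let $x\in X_k\cap R$, and suppose that there is no $R$--defective cell within distance $n_1$ of $(x,k)$. Let $\omega\in\{-1,1\}^d$ be an orientation in which the facets of $R$ are at least $(n_1+1)b$ sites away from $x$. We build two points of $X_{k-n_1}\cap R$ by applying proposition~\ref{cor} $n_1$ times.

Using the orientation $\omega$ each time, we get $x^+$ with $\omega\cdot(x^+-x)\geq10db$. Next, let $z$ be a point nearest to $x$ such that $B(z,b)\subset R$. At each step, use the orientation which points towards $z$ in every coordinate. This is allowed, and it keeps us in $B(z,2b)$. We get $x^-$ with $|x^--x|\leq3b$.

These two children satisfy the hypothesis of corollary~\ref{tree} for
$$\phi(x,k)=\frac{n_1}{db}\,\omega\cdot x+7k\,,\qquad A_0=n_1+7\,.$$
Let $A_1=CA_0^2$ be the constant given by that corollary. We say that $R$ is \emph{held} at time $k$ if, for each $x\in X_k\cap R$, an $A_1$--chain of $R$--defective cells starts from $(x,k)$ and has size at most the shortest side of $R$.

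\begin{lemma}\label{hold}
There exists $c>0$ such that the following holds for $m$ large and $t\geq m$. Let $R$ have sides between $m/2$ and $2m$. Suppose that it is covered by at most $d+1$ boxes with sides between $10b$ and $L$, where $L\geq2m$. There is an event of probability at least $1-te^{-cm}$ on which, if these boxes are held at time $k$, then $R$ is held at all the times of $[k+m,k+t]$. This event depends only on the non--forcing marks within distance $CL$ of $R\times[k,k+t]$.
\end{lemma}

\begin{proof}
Let $n=\lfloor m/(40b)\rfloor$, let $k+n\leq k'\leq k+2n$ and let $x\in X_{k'}\cap R$. Let $\omega$ point from $x$ towards the centre of $R$. We grow a tree from $(x,k')$ with the children defined above. We stop at a node if it is within distance $n_1$ of an $R$--defective cell (first kind), or else if its time is less than $k+n_1$ (second kind). The tree stays in $B(x,m/20)$, so the orientation $\omega$ remains allowed.

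By proposition~\ref{cor}, a leaf of the second kind is within distance $n_1$ of a point of $X_k\cap R$. That point lies in a held box, so an $(A_1+n_1)$--chain starts from the leaf. If there is such a leaf, corollary~\ref{tree} gives an $A_2$--chain of size at least $n/(2A_2)$ from the root, where $A_2=C(A_1+n_1)^2$. It lies within distance $CL$ of the root.

Our event is that no such chain starts from $R\times[k,k+t]$. It has the required probability by \eqref{count}. On this event, all the leaves are of the first kind. Corollary~\ref{tree} then gives an $A_1$--chain of $R$--defective cells from the root, whose size is necessarily less than $n$. So $R$ is held during $[k+n,k+2n]$. We iterate, with $R$ covering itself.
\end{proof}

\subsection{Filling a face}

Let $F$ be an $n$--dimensional face of a box $Q$, where $F=Q$ if $n=d$. It is the intersection of $d-n$ facets. Removing one of these facets from $Q$ gives a box $Q_j$, and $Q\setminus F$ is the union of the $d-n$ boxes $Q_j$.

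\begin{lemma}\label{face}
For $0\leq n\leq d$, there exists an integer $p$ such that the following holds for $m$ large. Let $Q$ have sides between $m$ and $2m$. There is an event of probability at least $1-m^{-3}$ on which, if the boxes $Q_j$ are held at time $k$, then $Q$ is held at time $k+m^p$. This event depends only on the marks within distance $2m^p$ of $Q\times\{k\}$, and not on the forcing marks before time $k$.
\end{lemma}

\begin{proof}
We use induction on $n$. Let $p'$ be the exponent for $n-1$, with $p'=1$ if $n=0$, and let $p=p'+5$. By lemma~\ref{hold}, we may assume that the $Q_j$ are held throughout $[k+m,k+m^p]$.

Let $m_0$ be a large constant. Let $I_0$ be the cube of side $m_0$ in $Q$ sitting at a corner which belongs to $F$. We enlarge it to $Q$ one layer at a time, always in a direction where it is shortest among those not yet complete. The boxes so obtained have aspect ratio at most $2$.

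Let $I\subset I'$ be two consecutive boxes, let $m'$ be the shortest side of $I'$, and suppose that $I$ is held.

\noindent$\bullet$ If the new layer is parallel to a facet containing $F$, then $I'$ is covered by $I$ and one of the $Q_j$. By lemma~\ref{hold}, $I'$ is held after a time $m'$. This is always the case when $n=0$.

\noindent$\bullet$ Otherwise, $(I'\setminus I)\cap F$ is an $(n-1)$--dimensional face of $I'$. The boxes associated with this face are $I$ and the $I'\cap Q_j$. By lemma~\ref{hold}, they are all held after a time $m'$. By the induction hypothesis, $I'$ is held after a further time $m'^{p'}$.

Each step thus requires an event of probability at least $1-2m'^{-3}$, and there are at most $2dm'$ steps for each value of $m'$. For $m_0$ large, all these events occur with probability at least $1/2$. The whole schedule is deterministic and lasts at most $Cm^{p'+2}$.

A trial at time $k_0$ succeeds if all the events of the schedule started at $k_0$ occur, and if moreover, during the real time interval of length $1/(4|I_0|)$ ending at $k_0P$:
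\begin{itemize}
\item $I_0$ receives no $+$ mark;
\item each site of $I_0$ receives a forcing mark.
\end{itemize}
These two conditions make $I_0$ minus, hence held, at time $k_0$. The first has probability at least $3/4$. The second is independent of the first and of the events of the schedule. So a trial succeeds with probability at least some $\pi>0$ which does not depend on $m$.

The $m$ trials at the times $k+im^{p'+3}$, $1\leq i\leq m$, are independent. After a success, $Q$ is held, and lemma~\ref{hold} keeps it held until time $k+m^p$. The total probability of failure is at most $(1-\pi)^m+m^Ce^{-cm}$, which is less than $m^{-3}$ for $m$ large.
\end{proof}

\subsection{Conclusion}

Let $Q$ be the cube of side $m$ centred at $x$. For $n=d$, lemma~\ref{face} requires no box to be held. Together with lemma~\ref{hold}, it shows that, for all $k$ large enough, $Q$ is held throughout $[k-m,k]$ with probability at least $1-2m^{-3}$.

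Suppose in addition that $\s^+$ and $\s^-$ disagree at $(x,kP)$. Follow the disagreement backwards along an influence path. Record its position at each multiple of $P$ and, inside a period, after every $b$ marks. Stop on reaching distance $m/(10b)$ from $(x,k)$. Consecutive recorded points are at distance at most $1$.

A stretch of $b$ marks within one period violates (R1), so it ends in a defective cell. A disagreement at $(y,k'P)$ in a regular cell forces $X_{k'-1}$ to meet $B(y,b)$, by (R1) and lemma~\ref{heal} with $\widetilde\s=\s^-$. Since $Q$ is held, an $(A_1+3)$--chain therefore starts from each recorded point.

We apply lemma~\ref{loop}, with $\phi=0$, to the recorded sequence travelled forth and back. It gives an $A_3$--chain of size at least $m/(10bA_3)$ from $(x,k)$, where $A_3=C(A_1+3)^2$. By \eqref{count},
$$\limsup_{k\to\infty}\Delta(kP)\leq2m^{-3}+2\exp\big(-m/(10bA_3)\big)\,.$$
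We let $m$ go to $\infty$ and use \eqref{sub} for the intermediate times. This proves proposition~\ref{dur}(ii) and completes the proof of theorem~\ref{main}.

\end{document}
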